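\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}

\newcommand{\ebf}[1]{\textbf{\emph{#1}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Bers}{Bers}
\setlist[enumerate]{label=(\roman*)}

\begin{document}

\title{Mating the Basilica with Siegel Discs of Arbitrary Type}
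\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a quadratic polynomial whose Julia set is connected and locally connected is conformally mateable with the basilica $z^2-1$ if and only if it lies outside the $1/2$-limb of the Mandelbrot set. The new cases are Siegel discs of any period, with no arithmetic condition on the rotation number. The proof is a regluing surgery which needs no estimates on the Siegel boundary.
\end{abstract}

\maketitle

\section{The Notion of Conformal Mating}

Write $K_c$ and $J_c$ for the filled Julia set and the Julia set of $f_c(z):=z^2+c$. Let $\mathcal M$ be the Mandelbrot set, and let $\mathcal L\subset\mathcal M$ consist of the parameters for which $J_c$ is locally connected. For $c\in\mathcal L$, the external ray of angle $t\in\R/\Z$ lands at a point $\gamma_c(t)$ which depends continuously on $t$.

Given $c_1,c_2\in\mathcal L$, form the quotient
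\[
K_{c_1}\vee K_{c_2}:=(K_{c_1}\sqcup K_{c_2})/\{\gamma_{c_1}(t)\sim\gamma_{c_2}(-t)\}.
\]
Together, the two polynomials induce a self-map of this space. A rational map $R$ is a \ebf{conformal mating} of $f_{c_1}$ and $f_{c_2}$ if this self-map is conjugate to $R$ by a homeomorphism $K_{c_1}\vee K_{c_2}\to\Ch$ which is conformal on $\mathring K_{c_1}\sqcup\mathring K_{c_2}$. When such an $R$ exists, the polynomials are \ebf{conformally mateable}.

In this paper one of the two polynomials is the \ebf{basilica} $f_{\mathbf B}(z):=z^2-1$. We denote by $L_{1/2}$ the $1/2$-limb of $\mathcal M$, \emph{including} its root $-3/4$. A parameter $c\in\mathcal M$ belongs to $L_{1/2}$ exactly when the rays of angles $1/3$ and $2/3$ land together. For $c\in\mathcal M\setminus L_{1/2}$, these rays land at the two points $z_1,z_2$ of the unique $2$-cycle of $f_c$. This cycle is repelling, and no other ray lands on it (see \cite{M2}).

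\begin{prop}[Douady \cite{Do}]\label{obstruction}
If $c\in\mathcal L\cap L_{1/2}$, then $K_c\vee K_{-1}$ is not a sphere. Hence $f_c$ and $f_{\mathbf B}$ are not conformally mateable.
\end{prop}

\section{Known Matings with the Basilica}

A mating with $f_{\mathbf B}$ has a superattracting $2$-cycle which contains only one of the critical points. It is therefore M\"obius conjugate to exactly one member of the \ebf{basilica family}
\[
R_a(z):=\frac{a}{z^2+2z},\qquad a\in\C\setminus\{0\}.
\]
Let $\cA_a$ be the basin of the cycle $\{0,\infty\}$. A direct computation shows that if $R_a$ has a fixed point of multiplier $\lambda$, then
\begin{equation}\label{multiplier}
a=\frac{8(1+\lambda)^2}{(2+\lambda)^3}.
\end{equation}
The following is the existence part of the Main Question of Yang \cite{Y}.

\begin{question}
Is $f_c$ conformally mateable with $f_{\mathbf B}$ for every $c\in\mathcal L\setminus L_{1/2}$?
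\end{question}

For postcritically finite $f_c$ the answer is yes, by Rees, Tan and Shishikura \cite{Re,Tan,Sh}. Ha\"issinsky and Tan \cite{HT} extended this to geometrically finite $f_c$. Three further results go beyond that setting. We call $c$ \ebf{renormalizable} if it belongs to a small copy of $\mathcal M$ of period at least $2$.

\begin{thm}[Aspenberg, Yampolsky \cite{AY}]\label{AY}
Suppose $c\in\mathcal M\setminus L_{1/2}$ is not renormalizable, and all cycles of $f_c$ in $\C$ are repelling. Then $f_c$ and $f_{\mathbf B}$ are conformally mateable.
\end{thm}

\begin{thm}[Dudko \cite{Du}]
Suppose $c\in\mathcal L\setminus L_{1/2}$ is either at least four times renormalizable, or not on the boundary of a hyperbolic component. Then $f_c$ and $f_{\mathbf B}$ are conformally mateable.
\end{thm}

\begin{thm}[Yang \cite{Y}]\label{Yang}
Suppose $f_c$ has a fixed Siegel disc whose rotation number is of bounded type. Then $f_c$ and $f_{\mathbf B}$ are conformally mateable, and the Siegel disc of the mating is a quasidisc with a critical point on its boundary.
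\end{thm}

Yampolsky and Zakeri \cite{YZ} had earlier mated two Siegel polynomials of bounded type. More recently, the basilica in theorem \ref{Yang} was replaced by a polynomial with a parabolic fixed point (Fu and Yang \cite{FY}), and by any postcritically finite quadratic polynomial (Fu and Zhang \cite{FZ}). All of these papers assume that the Siegel disc is fixed and of bounded type, a condition which holds only for a set of rotation numbers of measure zero. For the basilica, this leaves open the fixed Siegel discs of unbounded type, and the periodic Siegel discs which are renormalizable at most three times.

\section{Matings without Arithmetic Conditions}

Let $c\in\mathcal M\setminus L_{1/2}$. A compact set $X\subset K_c$ is \ebf{admissible} if
\[
0\in X,\qquad f_c(X)\subset X,\qquad X\cap\{z_1,z_2\}=\varnothing.
\]
Such a set exists exactly when the closure of the critical orbit misses the $2$-cycle. Our first theorem requires nothing else, not even local connectivity.

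\begin{thma}
Suppose $c\in\mathcal M\setminus L_{1/2}$, and let $X$ be admissible. Then there exist a parameter $a$, a quasiconformal homeomorphism $Q$ of $\Ch$, and a continuous surjection $\Lambda:K_c\to\Ch\setminus\cA_a$ with the following properties.
\begin{enumerate}
\item $Q\circ f_c=R_a\circ Q$ in a neighbourhood of $X$, and $Q=\Lambda$ on $X$.
\item $\Lambda\circ f_c=R_a\circ\Lambda$, and $\Lambda$ is conformal on $\mathring K_c$.
\item Every fibre of $\Lambda$ is a point, or a pair of iterated preimages of $\{z_1,z_2\}$.
\item If $c\in\mathcal L$, then $R_a$ is a conformal mating of $f_c$ and $f_{\mathbf B}$.
\end{enumerate}
\end{thma}

\begin{thmb}
Suppose $c\in\mathcal L$. Then $f_c$ and $f_{\mathbf B}$ are conformally mateable if and only if $c\notin L_{1/2}$. If $c\notin L_{1/2}$ and $f_c$ has a Siegel disc, of any period and any rotation number, then exactly one map $R_a$ realizes the mating, and its cycle of Siegel discs is the image of that of $f_c$ under a quasiconformal homeomorphism of the sphere.
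\end{thmb}

Local connectivity is needed even to define the mating, so theorem B settles the question completely. Petersen and Zakeri \cite{PZ} proved that the Julia set of $e^{2\pi i\theta}z+z^2$ is locally connected whenever the continued fraction entries of $\theta$ satisfy $\log a_n=O(\sqrt n)$. This gives the following.

\begin{cor}
Suppose $\log a_n=O(\sqrt n)$, as is the case for almost every $\theta$. Let $\lambda=e^{2\pi i\theta}$, and define $a$ by \eqref{multiplier}. Then $R_a$ is the conformal mating of $\lambda z+z^2$ and $f_{\mathbf B}$. Its Julia set is locally connected, and its Siegel disc is a Jordan domain with a critical point on the boundary.
\end{cor}

The proof of theorem A does not use Blaschke models for the Siegel disc, puzzles, or renormalization bounds. We join $z_1$ to $z_2$ by an invariant arc in the basin of infinity, and deform that basin until the arc is tiny compared with its distance to $X$ (sections \ref{secpath} and \ref{secbounds}). We then cut the sphere along the arc and glue it back so that $z_1$ meets $z_2$. The dynamics is damaged only near the other preimage of the arc, and we repair it by solving a fixed point problem in the universal Teichm\"uller space (section \ref{secsurgery}). Pulling back gives $\Lambda$ (section \ref{secsemi}).

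Several ingredients come from earlier work. The cut-and-paste operation is Timorin's \emph{regluing} \cite{Ti}, and the idea of describing a mating with the basilica through its lamination is Dudko's \cite{Du}. Pinching deformations are studied in \cite{HT,CT} under hypotheses which exclude Siegel discs, and Cui and Tan \cite{CT} also exploit the fact that modifications inside small nested discs cause little distortion. The lower bound in lemma \ref{area} is the Pommerenke--Levin--Yoccoz argument (see \cite{Hu}). The approximation by a flow is standard in the theory of parabolic bifurcations. The domain in lemma \ref{nice} is built like the nice sets of Rivera-Letelier \cite{RL}.

Of the known mating theorems, only theorem \ref{AY} is used, and only for the parameters that it covers. We make no claim about uniqueness of the mating for infinitely renormalizable $c$.

\section{The Construction of a Pinching Path}\label{secpath}

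Until the end of section \ref{secsemi}, we fix $c\in\mathcal M\setminus L_{1/2}$ and an admissible set $X$. The upper half plane is denoted by $\HH$.

\subsection{For the Blaschke product}

For $\mu\in(-1,0)$, let
\[
b_\mu(z):=\frac{z(z+\mu)}{1+\mu z}.
\]
Let $\kappa:\D\to\C$ be its Koenigs function, so that $\kappa\circ b_\mu=\mu\kappa$ and $\kappa'(0)=1$.

\begin{lem}\label{blaschke}
\begin{enumerate}
\item The inverse branch $\psi$ of $\kappa$ at $0$ extends univalently to the union of $\C\setminus\R$ and a disc about $0$.
\item The curve $\psi(i\R)$ misses the critical orbit. Its two ends land at the two points of the $2$-cycle of $b_\mu$ on $\partial\D$.
\item For every $y$ in the critical orbit, the hyperbolic distance in $\D$ from $y$ to $b_\mu^2(y)$ is at most $\log 8$.
\end{enumerate}
\end{lem}

\begin{proof}
The critical point $x\in\D$ lies in $(0,-\mu)$, and its orbit is real and never hits $0$. Since $\kappa$ is real on the real axis, $\psi$ sends non-real points to non-real points. So the relation $b_\mu(\psi(\zeta))=\psi(\mu\zeta)$ continues $\psi$ to each half plane without meeting a critical value. The identity $\kappa\circ\psi=\mathrm{id}$ gives injectivity.

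Each half of $\psi(i\R)$ is invariant under $b_\mu^2$, so it lands at a fixed point of $b_\mu^2$ on $\partial\D$. This is not the fixed point $1$ of $b_\mu$. Indeed, near $1$ the map $b_\mu$ preserves the upper half disc, whereas it exchanges the two halves of the curve, which lie in opposite half discs.

Finally, $b_\mu(x)=-x^2$, which gives $x^4\le b_\mu^2(x)\le x$. The hyperbolic distance from $x^4$ to $x$ is at most $\log 8$, and (iii) follows from the Schwarz lemma.
\end{proof}

\subsection{For the polynomial}

A standard surgery in the basin of infinity (see \cite{BF}) gives a quadratic rational map $F_1$ and a quasiconformal homeomorphism $\eta$ of $\Ch$ as follows. The map $\eta$ conjugates $f_c$ to $F_1$ near $K_c$, and is conformal on $\mathring K_c$. The complement $U_1$ of $\KK_1:=\eta(K_c)$ is the basin of an attracting fixed point, and $F_1|_{U_1}$ is conformally conjugate to $b_{-1/2}|_\D$. We carry $\kappa$ and $\psi$ over to $U_1$, and continue to write $z_1,z_2$ for the $2$-cycle.

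The \ebf{leaf} $\ell$ is the closure of $\psi(i\R)$. Being invariant, each half of $\psi(i\R)$ lands at a fixed point of $F_1^2$. In the Blaschke coordinate, the $\eta$-images of the rays of angles $1/3$ and $2/3$ also land on the $2$-cycle of $b_{-1/2}$. By Lindel\"of's theorem, $\ell$ is an arc from $z_1$ to $z_2$. Choose the labels so that $\psi(4^ni)\to z_1$. By the Schwarz lemma, $\psi(4^n\zeta)\to z_1$ locally uniformly on $\HH$.

For $s\in(0,1]$, define
\[
\Xi_s(re^{i\vartheta}):=r^se^{ia_s(\vartheta)}.
\]
Here $a_s$ is odd, commutes with $\vartheta\mapsto\vartheta+\pi$, equals $s\vartheta$ on $[0,\pi/4]$, and is affine on $[\pi/4,\pi/2]$ with $a_s(\pi/2)=\pi/2$. The map $\Xi_s$ is $(2/s)$-quasiconformal and preserves both axes. It conjugates multiplication by $-1/2$ to multiplication by
\[
\mu=\mu_s:=-2^{-s}.
\]
Pull back the Beltrami coefficient of $\Xi_s$ by $\kappa$, and extend it by zero to $\KK_1$. Let $\varphi_s$ integrate this coefficient. Then
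\[
F_s:=\varphi_s\circ F_1\circ\varphi_s^{-1}
\]
is rational. On $U_s:=\varphi_s(U_1)$ it is conformally conjugate to $b_{\mu_s}$, with inverse Koenigs map $\varphi_s\circ\psi\circ\Xi_s^{-1}$ up to scaling. Its leaf is $\ell_s=\varphi_s(\ell)$. Put $\KK_s:=\varphi_s(\KK_1)$ and $X_s:=\varphi_s(\eta(X))$.

\section{A Priori Bounds along the Path}\label{secbounds}

In this section $s\to0$, and constants may depend on $c$ and $X$ but not on $s$. Set
\[
\delta:=1+\mu_s,\qquad m:=\frac{\pi}{s\log4}=\frac{\pi}{2\delta}+O(1).
\]

\subsection{The torus at the $2$-cycle}

Let $\rho_s$ be the multiplier of the $2$-cycle of $F_s$. Let $L_s:\C\to\Ch$ be a linearizer at $z_1$, so that $L_s(0)=z_1$, $L_s'(0)\ne0$ and $F_s^2(L_s(w))=L_s(\rho_sw)$.

For $\zeta\in\HH$ and large $n$, the number $\rho_1^nL_1^{-1}(\psi(4^n\zeta))$, taken with the local inverse of $L_1$, does not depend on $n$. Let $e(\zeta)$ be a holomorphic logarithm of it. Then
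\[
L_1\circ\exp\circ\, e=\psi,\qquad e(\zeta/4)=e(\zeta)+\tau_1,
\]
where $\tau_1$ is a logarithm of $\rho_1$. Since $\psi$ is injective, $e$ embeds the annulus $\HH/(\zeta\sim4\zeta)$ in the torus $\C/(\tau_1\Z+2\pi i\Z)$.

Let $Y:=\{\pi/4\le\arg\zeta\le3\pi/4\}$. The complement of $e(Y)+2\pi i\Z$ consists of the $2\pi i\Z$-translates of an open $\tau_1$-invariant strip $\Sigma$, which projects to an annulus in the torus. Put
\[
Z:=\Sigma\setminus(e(\HH)+2\pi i\Z).
\]
This set is $\tau_1$-invariant, and its quotient by $\tau_1$ is compact. Since $\psi(\HH)\subset U_1$, we have:
\begin{equation}\label{inZ}
\text{if $w\neq0$ and $L_1(w)\in\KK_1$, then $w$ has a logarithm in $Z$.}
\end{equation}

The conjugacy $\varphi_s$ lifts to a $(2/s)$-quasiconformal homeomorphism $\Psi_s$ of $\C$ such that $\varphi_s\circ L_1\circ\exp=L_s\circ\exp\circ\,\Psi_s$. It commutes with translation by $2\pi i$, and $\Psi_s(\omega+\tau_1)=\Psi_s(\omega)+\tau_s$ for some logarithm $\tau_s$ of $\rho_s$. The map $\Theta_s:=\Psi_s/\tau_s$ descends to a homeomorphism onto the torus
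\[
\mathbb T_s:=\C/(\Z+(2\pi i/\tau_s)\Z),\qquad \area(\mathbb T_s)=\re(2\pi/\tau_s).
\]
On the strip $-m<\im v<0$, define
\[
q_s(v):=\Theta_s\circ e\circ\Xi_s^{-1}(4^{-sv}).
\]
This map is holomorphic and injective, and $q_s(v+1)=q_s(v)+1$.

Let $\nu,\nu'$ be the multipliers of the two fixed points of $F_s$ in $\KK_s$, counted with multiplicity. Put $\alpha:=1+\nu$ and $\alpha':=1+\nu'$, labelled so that $|\alpha|\le|\alpha'|$. The elementary symmetric functions of $\mu,\nu,\nu'$ satisfy $\sigma_3=\sigma_1-2$ and $\rho_s=2\sigma_1+\sigma_2$ (see \cite{M3}). These identities can be rewritten as
\begin{equation}\label{index}
\rho_s-1=\delta\alpha\alpha',\qquad \frac4{\rho_s-1}=\frac1\delta+\frac1\alpha+\frac1{\alpha'}-1.
\end{equation}

\begin{lem}\label{area}
We have $\re(2\pi/\tau_s)=m+O(1)$. The projection of $\Theta_s(\Sigma)$ to $\mathbb T_s$ has area $O(1)$.
\end{lem}

\begin{proof}
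The projection of $\Theta_s(e(Y))$ is the image under $q_s$ of a straight cylinder of modulus $m-\pi/(2\log4)$. Each essential closed curve in it has length at least $1$. By the length--area inequality, its area is at least $m-O(1)$. In particular $\re(2\pi/\tau_s)\ge m-O(1)$. Hence $\tau_s\to0$, and $1/(\rho_s-1)=1/\tau_s+O(1)$.

If $|\nu|\ge1$, then $\re(1/\alpha)\le1/2$. If $|\nu|<1$, then $\nu$ is the multiplier of the attracting fixed point of $f_c$, and so does not depend on $s$. The same holds for $\nu'$. Thus \eqref{index} gives $\re(2\pi/\tau_s)\le\pi/(2\delta)+O(1)=m+O(1)$. Both assertions follow.
\end{proof}

\begin{lem}\label{oscillation}
For every compact $C\subset\Sigma$ we have $\diam\Theta_s(C)=O(s^{-1/2})$. Moreover,
\[
4/\tau_s=1/\delta+O(\delta^{-1/2}).
\]
\end{lem}

\begin{proof}
Let $\Theta$ be a $K$-quasiconformal embedding of a disc $D(\omega,2r)$ in $\C$. By the length--area method, some concentric circle of radius between $r$ and $2r$ has an image of length $O\big((K\area\Theta(D(\omega,2r)))^{1/2}\big)$. This length bounds $\diam\Theta(D(\omega,r))$. Now cover $C$ by a connected finite union of discs whose doubles lie in $\Sigma$ and embed in the torus. The first claim follows from lemma \ref{area}.

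For the second claim, the real part is given by lemma \ref{area}. To bound the imaginary part, let $\omega_+:=e(\exp(\pi i/8))$ and $\omega_-:=e(\exp(7\pi i/8))$. These points lie in the two translates of $\Sigma$ adjacent to $e(Y)$. So, for one choice of sign, $\omega_+$ and $\omega_-\pm2\pi i$ lie in the same translate. By the first claim,
\[
\Theta_s(\omega_+)-\Theta_s(\omega_-)=\pm2\pi i/\tau_s+O(s^{-1/2}).
\]
On the other hand, $\Theta_s(\omega_\pm)=q_s(v_\pm)$, where $v_\pm$ are purely imaginary and lie at distance $\pi/(8\log4)$ from the two edges of the strip. The Koebe distortion theorem and the relation $q_s(v+1)=q_s(v)+1$ show that $q_s'=O(1)$ on the horizontal lines through $v_\pm$. By Cauchy's theorem, the periodic function $q_s(v)-v$ has the same mean on these two lines. Hence $\re(q_s(v_+)-q_s(v_-))=O(1)$. We conclude that $\im(2\pi/\tau_s)=O(s^{-1/2})$.
\end{proof}

\subsection{The limiting flow}

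By \eqref{index} and lemma \ref{oscillation}, $\alpha\alpha'\to4$ and $1/\alpha+1/\alpha'=O(\delta^{-1/2})$. For small $s$ it follows that $|\alpha|\le3$, $|\alpha'|\ge1$, and $\delta/\alpha=O(\delta^{1/2})$.

Normalize $F_s$ so that the attracting fixed point in $U_s$ is $0$, the fixed point of multiplier $\nu$ is $\infty$, and
\[
F_s(z)=\frac{z(z+\mu)}{1+\nu z}.
\]
Since $|\nu|\le4$, there are radii $r_1,r_2>0$ independent of $s$ such that $F_s$ is injective on $\{|z|<r_1\}$, and the image of this disc contains $\{|z|<r_2\}$. As $F_s$ has degree two, it has a second inverse branch $j$ on $\{|z|<r_2\}$. This branch omits $\infty$ and $\{|z|<r_1\}$, and $j(0)=-\mu$.

A direct computation gives
\[
F_s^2(z)=z+z\,\frac{\big((1-\nu)z+\mu-1\big)\big(\alpha z^2+\delta\alpha z+\delta\big)}{(1+\nu z)(1+\nu\delta z+\nu z^2)}.
\]
Put $z=\varepsilon u$, where $\varepsilon^2=-\delta/\alpha\to0$. In the coordinate $u$, we have, locally uniformly on $\C$,
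\begin{equation}\label{euler}
F_s(u)=-u+o(1),\qquad F_s^2(u)=u+2\delta\big(u^3-u+o(1)\big).
\end{equation}
The $2$-cycle tends to $\{1,-1\}$. Choose the sign of $\varepsilon$ so that $z_1\to1$.

By the convergence of Euler's method, $\lfloor t/2\delta\rfloor$ iterates of $F_s^2$ converge to the time $t$ flow of $\dot u=u^3-u$, locally uniformly where that flow is defined. In the coordinate $w=1-u^{-2}$, the flow is $\dot w=2w$. So the basin of $u=0$ is
\[
\mathcal W:=\C\setminus\{u\in\R:|u|\ge1\}.
\]

We also need the convergence of Koenigs functions. On a small fixed disc about $0$, we have $F_s^2(u)=\mu^2u(1+O(\delta|u|))$, and so $|F_s^2(u)|\le(1-\delta)|u|$. The product formula then shows that the Koenigs functions, normalized to have derivative $1$, form a normal family on this disc. Divide the functional equation by $\delta$ and pass to the limit. This shows that every limit linearizes the flow, and so equals $u/\sqrt{1-u^2}$. The same argument applies to the inverse branch of $F_s^2$ at $z_1$, which contracts a fixed disc about $z_1$.

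\begin{lem}\label{flow}
The following hold in the coordinate $u$.
\begin{enumerate}
\item For small $s$, a given compact subset of $\mathcal W$ lies in $U_s$, and its forward orbit stays in a bounded set independent of $s$.
\item The leaves $\ell_s$ converge to $[-1,1]$.
\item If $L_s'(0)=1/2$, then $L_s(w)\to(1-w)^{-1/2}$ locally uniformly on $\D$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the convergence to the flow and the contraction near $0$. Part (iii) holds near $w=0$ by the preceding discussion. It spreads to $\D$ through the identity $L_s(\rho_s^nw)=F_s^{2n}(L_s(w))$, since $\rho_s=1+4\delta+o(\delta)$.

For (ii), let $\psi_s$ be the inverse Koenigs map at $0$, with $\psi_s'(0)=1$. It is univalent on the union of a fixed disc about $0$ and the complement of a line $\Gamma_s$ through $0$. The leaf is the closure of the image of the perpendicular line. Near $0$, we have $\psi_s(\zeta)\to\zeta/\sqrt{1+\zeta^2}$. If $\Gamma_s\to\Gamma$ along a subsequence, then by normality this limit continues meromorphically to $\C\setminus\Gamma$. It has branch points at $\pm i$, so $\Gamma=i\R$.

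Hence $\psi_s$ converges near every compact subset of $\R$, and the limit maps $\R$ onto $(-1,1)$. Far enough along the leaf, a fundamental segment lies in an arbitrarily small disc about $1$ or $-1$. The rest of that end is obtained from the segment by the contracting inverse branch of $F_s^2$.
\end{proof}

\subsection{The isolation of the leaf}

The next proposition is the main use of admissibility.

\begin{prop}\label{far}
For every $M$, the set $X_s$ misses $\{|u|\le M\}$ when $s$ is small.
\end{prop}

\begin{proof}
Suppose that $x_s\in X_s$ converges to a finite point $x$ along a sequence $s\to0$. By lemma \ref{flow}(i), $x\notin\mathcal W$. Replacing $x_s$ by $F_s(x_s)$ if necessary, we may assume that $x\in[1,\infty)$. By lemma \ref{flow}(iii) and Hurwitz's theorem, $x_s=L_s(w_s)$ with $w_s\to1-x^{-2}\in[0,1)$.

We have $w_s\ne0$, because $z_1\notin X_s$. By \eqref{inZ}, $w_s=\exp\Psi_s(\omega_s)$ for some $\omega_s\in Z$ with $L_1(\exp\omega_s)\in X_1$. Since $X_1$ misses a neighbourhood of $z_1$, the numbers $\re\omega_s$ are bounded below. Hence $\omega_s=\omega_s'+n_s\tau_1$, where the integers $n_s$ are bounded below, and $\omega_s'$ stays in a compact subset of $\Sigma$.

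We compare $\omega_s$ with a reference point. Let $y$ be the $F_1$-preimage of $z_2$ other than $z_1$. It lies in the Julia set, so $y=L_1(\exp\omega^*)$ for some $\omega^*\in Z$. The point $\varphi_s(y)$ is in the image of $j$, so its $u$-coordinate tends to $\infty$. By lemma \ref{flow}(iii), $\liminf\re\Psi_s(\omega^*)\ge0$. Now $\tau_s=O(s)$ and $\re\tau_s>0$, so lemma \ref{oscillation} gives
\[
\log|w_s|=\re\Psi_s(\omega_s')+n_s\re\tau_s\ge\re\Psi_s(\omega^*)-O(s^{1/2}).
\]
Thus $\liminf|w_s|\ge1$, which is a contradiction.
\end{proof}

The \ebf{co-leaf} is $\ell_s':=j(\ell_s)$, so that $F_s^{-1}(\ell_s)=\ell_s\sqcup\ell_s'$. Near it we use the affine coordinate
\[
\xi:=\frac{z+\mu}{\varepsilon j'(0)},\qquad B(r):=\{|\xi|<r\}.
\]
By the Koebe theorems, $j'(0)$ is bounded. Also, $F_s$, read from the coordinate $\xi$ to the coordinate $u$, converges to the identity locally uniformly.

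\begin{thm}[the Isolation Theorem]\label{isolation}
Fix $M>3$ and a compact set $T\subset B(M)\setminus\R$ in the $\xi$-plane. For all small $s$, the following hold.
\begin{enumerate}
\item $F_s$ is injective on $B(M)$, and $\ell_s'\subset B(2)$.
\item $B(M)$ is disjoint from $\ell_s$, from $X_s$, and from the closures of both critical orbits. Moreover, $F_s(B(M))$ is disjoint from $X_s$.
\item $T\subset U_s$, and $F_s^n(T)\cap B(M)=\varnothing$ for all $n\ge1$.
\end{enumerate}
\end{thm}

\begin{proof}
In the coordinate $z$, the disc $B(M)$ shrinks to $1$, while bounded sets of the $u$-plane shrink to $0$. So lemma \ref{flow} and proposition \ref{far} give everything except the statement about the critical orbit in $U_s$.

Suppose that a point $y$ of this orbit lies in $B(M)$. The point $j(z_2)\in\KK_s$ also lies in $B(M)$. In the coordinate $z$, we have $|y-j(z_2)|\to0$ and $|F_s^2(y)-j(z_2)|\to1$. The domain $U_s\subset\C$ is simply connected, so its hyperbolic density is at least $1/(2|z-j(z_2)|)$. Hence the hyperbolic distance from $y$ to $F_s^2(y)$ tends to $\infty$. This contradicts lemma \ref{blaschke}(iii).
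\end{proof}

\section{The Construction of the Candidate Mating}\label{secsurgery}

Let $N$ be a large absolute constant, to be specified below. Apply theorem \ref{isolation} with
\[
M:=N^4,\qquad T:=\{|\xi-iN^2/4|\le N^2/8\}.
\]
Fix any sufficiently small $s$, and drop it from the notation $F,U,\KK,\ell,\ell'$. In this section, $C$ denotes absolute constants.

All inverse branches $g$ of $F^n$ are defined and univalent on $B(M)$. For $A\subset B(M)$, we call $g(A)$ a \ebf{pullback of $A$ of depth $n$}. By theorem \ref{isolation}(iii), the pullbacks of $T$ are pairwise disjoint.

\subsection{A nice domain}

Put $E:=B(3)$.

\begin{lem}\label{nice}
If $N$ is large, there is a simply connected domain $V$ with $B(N)\subset V\subset B(2N)$ and with the following properties.
\begin{enumerate}
\item Every pullback of $B(N^2)$ of positive depth is contained in $V$ or disjoint from $V$.
\item Let $V_{\mathrm{ret}}:=V\cap\bigcup_{n\ge1}F^{-n}(V)$. For every Riemann map $\pi:\D\to V$,
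\[
\area\pi^{-1}(V_{\mathrm{ret}})\le C/N^2,\qquad\diam\pi^{-1}(\overline E)\le C/N.
\]
\end{enumerate}
\end{lem}

\begin{proof}
We work in the coordinate $\xi$. A branch $g$ of positive depth omits the fixed point $\infty$. It also omits $\xi=0$, which is mapped to the attracting fixed point. By the Koebe theorems,
\[
\diam g(B(2N^2))\le C(N^2/M)|g(0)|.
\]
So if $g(B(2N^2))$ meets $B(2N^2)$, its diameter is at most an absolute constant $C_0$. Take $N>C_0$.

We claim that if $A$ is a connected union of pullbacks of $B(N^2)$ of depths between $1$ and $n$, and $A$ meets $B(N^2)$, then $\diam A\le C_0$. We use induction on $n$. Let $k\ge1$ be the least depth occurring in $A$. Then $F^k(A)$ is a connected union of $B(N^2)$ and of pullbacks of depths between $1$ and $n-k$. By the inductive hypothesis, $F^k(A)\subset B(N^2+C_0)\subset B(2N^2)$. Since $A$ is connected, it lies in a single pullback of $B(2N^2)$. This proves the claim.

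Take the union of $B(N)$ with all pullbacks of $B(N^2)$ of positive depth, and let $V'$ be its component containing $B(N)$. By the claim, $V'\subset B(2N)$. Let $V$ be the union of $V'$ and its bounded complementary components. A pullback either lies in $V'$ or lies in one complementary component of $V'$. This gives (i).

By (i), $V_{\mathrm{ret}}$ is the union of the sets $g(V)$ over the branches with $g(B(N^2))\subset V$. For such a branch, $\pi^{-1}\circ g$ is univalent on $B(N^2)$. Both $V$ and $T$ lie in $B(N^2/2)$, so the Koebe distortion theorem gives
\[
\area\pi^{-1}(g(V))\le CN^{-2}\area\pi^{-1}(g(T)).
\]
The sets $\pi^{-1}(g(T))$ are disjoint subsets of $\D$, and summing gives the area bound. The diameter bound is the Cauchy estimate for $\pi^{-1}:B(N)\to\D$.
\end{proof}

It follows from (i) that two distinct pullbacks of $V$ are either disjoint, or the deeper one is compactly contained in the other.

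\subsection{Regluing the leaf}

Cut the sphere along $\ell$. Its two banks are parametrized by $\psi(iy+0)$ and $\psi(iy-0)$, for $y\in[-\infty,\infty]$. On each bank, identify $y$ with $-y$. The result is a topological sphere $S$, in which $z_1$ and $z_2$ have become a single point $\beta$. We say that $S$ is obtained by \ebf{regluing} $\ell$.

Along each folded bank, use the square of the Koenigs coordinate as a chart. This makes $S\setminus\{\beta\}$ a Riemann surface. Multiplication by $\mu$ exchanges the banks and commutes with the folding. So $F$ induces a holomorphic map near the reglued leaf, away from $\beta$. The two fold points form an attracting $2$-cycle.

The inverse branches of $F$ along $\{z_1,z_2\}$ induce an injective self-map of a neighbourhood of $\beta$, whose iterates converge uniformly to $\beta$. Thus $\beta$ is surrounded by infinitely many disjoint, conformally isomorphic annuli, and is therefore a puncture. We conclude that $S$ is a Riemann sphere, and that $F$ induces a holomorphic map $S\setminus\ell'\to S$. We regard $\Ch\setminus\ell$ as a subset of $S$.

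The Jordan domain $F(E)$ contains $\ell$. After regluing, it becomes a Jordan domain in $S$ with the same analytic boundary. Choose an orientation preserving diffeomorphism from $\overline E$ onto the closure of this domain which agrees with $F$ near $\partial E$, and extend it by $F$ outside $E$. We obtain a quasiregular map
\[
G:S\to S
\]
of degree two. We have no control over its dilatation in $E$, and orbits may return to $E$ infinitely often. Both difficulties are dealt with next.

\subsection{A fixed point in Teichm\"uller space}

Let $\mathcal Q$ be the Banach space of holomorphic functions $\phi$ on $\{|z|>1\}$ with
\[
\|\phi\|:=\sup(|z|^2-1)^2|\phi(z)|<\infty.
\]
For a Beltrami coefficient $\sigma$ on $\D$, let $w_\sigma=z+O(1/z)$ be the quasiconformal map with coefficient $\sigma$ in $\D$ and $0$ outside. Let $\Bers(\sigma)\in\mathcal Q$ be the Schwarzian derivative of $w_\sigma$ on $\{|z|>1\}$. We use three classical facts (see \cite{L}).
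\begin{itemize}
\item The map $\Bers$ is holomorphic, and is equivariant under $\operatorname{Aut}(\D)$.
\item (Ahlfors--Weill) There is a complex linear map $\phi\mapsto\sigma_\phi$ with $\|\sigma_\phi\|_\infty=\|\phi\|/2$, such that $\Bers(\sigma_\phi)=\phi$ whenever $\|\phi\|<2$.
\item If $\Bers(\sigma)=\Bers(\sigma')$, then $\sigma=k^*\sigma'$ for a quasiconformal map $k:\D\to\D$ which is the identity on $\partial\D$. Such a map moves points a bounded hyperbolic distance.
\end{itemize}

\begin{lem}\label{bers}
There exists $\epsilon_0>0$ with the following property. Let $A\subset\D$ be measurable and $A'\subset\D$ compact. Suppose that $\area\gamma(A)\le\epsilon_0$ and $\diam\gamma(A')\le\epsilon_0$ for all $\gamma\in\operatorname{Aut}(\D)$. If a Beltrami coefficient $\sigma$ vanishes off $A\cup A'$, and $|\sigma|\le1/2$ off $A'$, then $\|\Bers(\sigma)\|\le1/2$.
\end{lem}

\begin{proof}
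Suppose not. By equivariance, there are $\sigma_n,A_n,A_n'$ as above, with $\area A_n\to0$ and $\diam A_n'\to0$, such that
\[
\lim_{z\to\infty}|z^4\Bers(\sigma_n)(z)|\ge1/4.
\]
We may assume that $A_n'$ converges to a point $y\in\overline\D$. The maps $w_{\sigma_n}$ are uniformly bounded on bounded sets, and are $3$-quasiconformal off $A_n'$. So a subsequence converges locally uniformly on $\Ch\setminus\{y\}$ to an embedding. Since $\sigma_n\to0$ in measure, the limit is conformal. The singularity at $y$ is removable, and the normalization forces the limit to be the identity. This contradicts the displayed inequality.
\end{proof}

Now fix $N$ so large that both bounds in lemma \ref{nice}(ii) are less than $\epsilon_0$.

\begin{thm}\label{surgery}
There are quasiconformal maps $k:S\to S$ and $H:S\to\Ch$ such that $k$ is the identity off $V$, and
\[
R:=H\circ G\circ k\circ H^{-1}
\]
is a quadratic rational map. The map $H$ is conformal on every open set whose forward orbit under $F$ misses $V$.
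\end{thm}

\begin{proof}
Identify $V$ with $\D$ by a Riemann map. For $\|\phi\|<1$, define a Beltrami coefficient $\hat\sigma_\phi$ on $S$ as follows. On the set of points which first enter $V$ at time $n\ge0$, it is $(F^n)^*\sigma_\phi$. At all other points it is zero. Then $|\hat\sigma_\phi|\le1/2$, and $\hat\sigma_\phi$ depends linearly on $\phi$. By construction, $G^*\hat\sigma_\phi=\hat\sigma_\phi$ off $V$.

The map
\[
\mathcal T(\phi):=\Bers\big((G^*\hat\sigma_\phi)|_V\big)
\]
is holomorphic on the unit ball of $\mathcal Q$. On $V\setminus\overline E$ we have $G=F$. There, $G^*\hat\sigma_\phi$ is bounded by $1/2$ and vanishes off $V_{\mathrm{ret}}$. Lemmas \ref{nice} and \ref{bers} give $\|\mathcal T(\phi)\|\le1/2$. By the Earle--Hamilton theorem \cite{EH}, a holomorphic map from a ball in a Banach space into a smaller concentric ball has a fixed point. Let $\phi$ be a fixed point of $\mathcal T$.

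Then $\sigma_\phi=k^*G^*\hat\sigma_\phi$ on $V$, where $k:V\to V$ is quasiconformal and moves points a bounded hyperbolic distance. So $k$ extends by the identity to a homeomorphism of $S$. By the Bers--Rickman gluing lemma (see \cite[Chapter I]{DH}), the extension is quasiconformal, and its derivative is the identity almost everywhere off $V$. Hence $\hat\sigma_\phi$ is invariant under $G\circ k$. Let $H$ integrate it.
\end{proof}

The map $R$ has an attracting $2$-cycle, whose basin we denote by $\cA$. The critical orbits of $G\circ k$ are those of $F$. In particular, the disc $H(B(M))$ misses the postcritical set of $R$.

\section{The Construction of the Semiconjugacy and the Proof of Theorem A}\label{secsemi}

\subsection{Regluing all the leaves}

From now on, the word \ebf{leaf} refers to $\ell$ or to any pullback of $\ell'$. The leaves are pairwise disjoint arcs. Each has its two ends in $\KK$, and the rest of it lies in $U$. We transport the regluing of $\ell$ to every leaf by the dynamics.

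Let $S_n$ be the sphere obtained by regluing the leaves in $F^{-n}(\ell)$, so that $S_0=S$. Then $F$ induces holomorphic double covers $S_{n+1}\to S_n$, which we also denote by $F$. A pullback of $V$ of depth $n$ misses $F^{-n}(\ell)$, so it is a subset of $S_n$. To pass from $S_n$ to $S_{n+1}$, one reglues one leaf inside each of these pullbacks.

The leaves are locally finite in $U$. Regluing all of them in $U$ gives a disconnected Riemann surface $U^\sharp$, on which $F$ acts. Finally, let $\Omega\supset\KK$ be the sphere with all leaves removed except for their ends. There are natural continuous maps $\iota_n:\Omega\to S_n$.

\begin{prop}\label{semiconj}
There is a continuous map $h:\Omega\to\Ch$ with $h\circ F=R\circ h$ and with the following properties.
\begin{enumerate}
\item Two distinct points have the same image if and only if they are the ends of a leaf.
\item The restriction of $h$ to $U\cap\Omega$ extends to a conformal isomorphism $h^\sharp:U^\sharp\to\cA$.
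\item $h(\KK)=\Ch\setminus\cA$, and $h$ is conformal on $\mathring\KK$.
\item $h=H$ on $X_s$.
\end{enumerate}
\end{prop}

\begin{proof}
Define $k_0:S_1\to S_0$ to be $((G\circ k)|_V)^{-1}\circ F$ on the reglued copy of $V$, and the identity elsewhere. Near $\partial V$ it agrees with $k^{-1}$, so it is a homeomorphism, and $G\circ k\circ k_0=F$. Define $k_n:S_{n+1}\to S_n$ to be $g\circ k_0\circ g^{-1}$ on each pullback $g(V)$ of depth $n$, and the identity elsewhere. Then $F\circ k_n=k_{n-1}\circ F$ for $n\ge1$. Therefore the homeomorphisms
\[
H_n:=H\circ k_0\circ\dots\circ k_{n-1}:S_n\to\Ch
\]
satisfy
\[
R\circ H_{n+1}=H_n\circ F,\qquad H_{n+1}=H_n\ \text{ off }F^{-n}(V).
\]

For a pullback $W$ of $V$ of depth $n$, put $W^*:=H_n(W)$. Since pullbacks are nested or disjoint, every $H_p$ with $p\ge n$ maps the reglued copy of $W$ onto $W^*$. The set $W^*$ is the image of $H(V)$ under an inverse branch of $R^n$ defined on $H(B(M))$.

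We now apply the shrinking lemma \cite{LM}: if a domain is not contained in a rotation domain, then the images of any compact subset under univalent inverse branches have spherical diameters tending to zero, uniformly as the depth grows. The discs $B(M)$ and $H(B(M))$ meet attracting basins. Hence $\diam W$ and $\diam W^*$ tend to zero uniformly with the depth. If $H_p\iota_p(x)\ne H_n\iota_n(x)$ for some $p>n$, then both points lie in one set $W^*$ of depth at least $n$. So $H_n\circ\iota_n$ converges uniformly to a continuous semiconjugacy $h$. Property (iv) is clear, since $X_s$ meets no pullback of $V$.

\smallskip
\noindent\emph{Proof of (i).} The ends of a leaf are identified by $\iota_n$ for all large $n$. Let $x\ne y$ be any other pair. Choose $n$ so that no pullback of $V$ of depth at least $n$ contains both points. Let $W_x$ be the largest such pullback containing $x$, or $\{\iota_n(x)\}$ if there is none. Define $W_y$ in the same way. These are disjoint subsets of $S_n$, so it suffices to show that $h(x)\in H_n(W_x)$.

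This is clear if $W_x$ is a point. Otherwise $H_n(W_x)=W_x^*$, by maximality. If $x$ lies in no deeper pullback, then $H_p\iota_p(x)$ is eventually a constant point of $W_x^*$. If $x$ lies in a deeper pullback $W'\Subset W_x$, then the sequence eventually stays in $(W')^*\Subset W_x^*$. In both cases $h(x)\in W_x^*$.

\smallskip
\noindent\emph{Proof of (ii).} Let $\mathcal N\subset S_0$ be a small forward invariant open neighbourhood of the attracting $2$-cycle, disjoint from $V$. Then $H$ is conformal on $\mathcal N$. Let $\mathcal N_n\subset S_n$ be the preimage of $\mathcal N$ under $F^n$. It meets no pullback of $V$ of depth at least $n$, so $H_p=H_n$ on $\mathcal N_n$ for $p\ge n$. From $R^n\circ H_n=H\circ F^n$, we see that $H_n$ maps $\mathcal N_n$ conformally onto $R^{-n}(H(\mathcal N))$. The sets $\mathcal N_n$ exhaust $U^\sharp$, and their images exhaust $\cA$.

We record a consequence. A point of $U$ corresponds to at most two points of $U^\sharp$. Hence
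\begin{equation}\label{cluster}
\text{if $y_n\in\Omega$ and $y_n\to y\in U$, then $h(y_n)$ accumulates only in $\cA$.}
\end{equation}

\smallskip
\noindent\emph{Proof of (iii).} For $p\ge n$, the set $H_p\iota_p(\KK)$ misses the open set $R^{-n}(H(\mathcal N))$. So $h(\KK)$ misses $\cA$. Conversely, each $H_n\iota_n(\Omega)$ is dense, so $h(\Omega)$ is dense. Given $x\notin\cA$, choose $y_n\in\Omega$ with $h(y_n)\to x$ and $y_n\to y$. By \eqref{cluster}, $y\in\KK$, and so $h(y)=x$.

By Sullivan's theorem, every point of $\mathring\KK$ is attracted to an attracting or parabolic cycle, or eventually falls into a Siegel disc. Such a cycle lies in $X_s$. The boundary of such a disc also lies in $X_s$. Since $V$ is connected, meets $U$ and misses $X_s$, it is disjoint from the disc. In all cases, the point has a neighbourhood $O$ such that $F^p(O)\cap V=\varnothing$ for all $p$ beyond some $n$. Then $h=H_n$ on $O$, and $R^n\circ H_n=H\circ F^n$ is holomorphic there.
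\end{proof}

\subsection{Comparison with the squaring map}

The whole construction also applies to $f_0(z)=z^2$, with the admissible set $\{0\}$. We mark the resulting objects with a circle, and take $s$ small enough for both $f_c$ and $f_0$. Put
\[
\Lambda_1:=h\circ\varphi_s\circ\eta\ \text{ on }K_c,\qquad \Lambda_1^\circ:=h^\circ\circ\varphi_s^\circ\circ\eta^\circ\ \text{ on }\overline\D.
\]

The quadratic map $R^\circ$ has a superattracting fixed point and an attracting $2$-cycle. So we may normalize it as a polynomial $f_{c'}$, and then $\cA^\circ=\mathring K_{c'}$. The map $\Lambda_1^\circ$ is continuous on $\overline\D$, and on $\D$ it is a conformal conjugacy from $z^2$ to $f_{c'}$ sending $0$ to $\infty$. It is therefore the inverse B\"ottcher map composed with $1/z$. In particular,
\begin{equation}\label{loop}
\Lambda_1^\circ(e^{2\pi it})=\gamma_{c'}(-t).
\end{equation}

Both $F^\circ|_{U^\circ}$ and $F|_U$ are conformally conjugate to $b_\mu$. This gives a conformal conjugacy $\chi:U^\circ\to U$, which respects the leaves and their regluing. It induces an isomorphism $\chi^\sharp$ of the reglued basins. We obtain a conformal conjugacy
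\[
\Lambda_2:=h^\sharp\circ\chi^\sharp\circ((h^\circ)^\sharp)^{-1}:\mathring K_{c'}\to\cA.
\]

\begin{prop}\label{mating}
If $c\in\mathcal L$, then $\Lambda_2$ extends continuously to $K_{c'}$, and $\Lambda_1,\Lambda_2$ realize $R$ as a conformal mating of $f_c$ and $f_{c'}$.
\end{prop}

\begin{proof}
The domain $U^\circ$ is a Jordan domain, and $\partial U$ is locally connected. So $\chi$ extends continuously to $\overline{U^\circ}$. Put $p^\circ(t):=\varphi_s^\circ\eta^\circ(e^{2\pi it})$ and $p(t):=\varphi_s\eta(\gamma_c(t))$. In the Blaschke coordinate, each of these loops is given by a circle homeomorphism which conjugates angle doubling to $b_\mu$, and the two have the same orientation. Such a conjugacy is unique. Hence $\chi(p^\circ(t))=p(t)$.

By \eqref{loop}, each $x\in J_{c'}$ equals $h^\circ(y)$ for some $y\in\partial U^\circ$. Define $\Lambda_2(x):=h(\chi(y))$. This is well defined by proposition \ref{semiconj}(i), because $\chi$ sends the ends of a leaf to the ends of a leaf. We now have
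\[
\Lambda_2\circ h^\circ=h\circ\chi\quad\text{on }\overline{U^\circ}\cap\Omega^\circ.
\]

To check continuity, let $x_n\in K_{c'}$ converge to $x\in J_{c'}$. The set $h^\circ(U^\circ\cap\Omega^\circ)$ is dense in $\mathring K_{c'}$, where $\Lambda_2$ is continuous. So after a small perturbation, we may assume that $x_n=h^\circ(y_n)$ with $y_n\in\overline{U^\circ}\cap\Omega^\circ$. Pass to a subsequence with $y_n\to y$. By \eqref{cluster}, $y\in\partial U^\circ$. Thus $h^\circ(y)=x$, and
\[
\Lambda_2(x_n)=h(\chi(y_n))\to h(\chi(y))=\Lambda_2(x).
\]

By construction, $\Lambda_1(\gamma_c(t))=h(p(t))=\Lambda_2(\gamma_{c'}(-t))$. So $\Lambda_1$ and $\Lambda_2$ induce a continuous semiconjugacy $K_c\vee K_{c'}\to\Ch$, which is conformal on the interiors. It is onto, because $\Lambda_1(K_c)=\Ch\setminus\cA$ and $\Lambda_2(\mathring K_{c'})=\cA$.

Every class in $K_c\vee K_{c'}$ either meets $K_c$ or is a single point of $\mathring K_{c'}$, and $\Lambda_2$ is injective on $\mathring K_{c'}$. So for injectivity, it is enough to consider distinct $x,x'\in K_c$ with $\Lambda_1(x)=\Lambda_1(x')$. These points correspond to the ends of a leaf of $F$. That leaf is the $\chi$-image of a leaf of $F^\circ$, whose ends we write as $p^\circ(t)$ and $p^\circ(t')$. Then $\{x,x'\}=\{\gamma_c(t),\gamma_c(t')\}$, and \eqref{loop} gives $\gamma_{c'}(-t)=\gamma_{c'}(-t')$. Thus $x\sim x'$. A continuous bijection from a compact space to $\Ch$ is a homeomorphism, and the proof is complete.
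\end{proof}

\begin{proof}[Proof of theorem A]
It remains to make the $2$-cycle superattracting. By the usual surgery in a hyperbolic component (see \cite[Chapter 4]{BF}), we can modify $f_{c'}$ on a compact subset of $\mathring K_{c'}$ to get a quasiregular map with an invariant Beltrami coefficient supported in $\mathring K_{c'}$, whose straightening by a quasiconformal map $Q_0$ is $f_{\mathbf B}$. The map $Q_0$ is conformal in the basin of infinity, so it preserves external angles.

Transport the modification and the coefficient to $\cA$ by the conformal conjugacy $\Lambda_2$, and extend the coefficient by zero. Let $Q_1$ integrate it. With a suitable normalization, the straightened map is some $R_a$. Put $\Lambda:=Q_1\circ\Lambda_1$. Then $\Lambda$ maps $K_c$ onto $\Ch\setminus\cA_a$, and proposition \ref{semiconj} gives (ii) and (iii). If $c\in\mathcal L$, then by proposition \ref{mating} the maps $\Lambda$ and $Q_1\circ\Lambda_2\circ Q_0^{-1}$ realize $R_a$ as a conformal mating of $f_c$ and $f_{\mathbf B}$. This is (iv).

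For (i), let $I:\Ch\to S$ be the diffeomorphism which equals $G\circ(F|_E)^{-1}$ on $F(E)$ and the identity elsewhere. Put
\[
Q:=Q_1\circ H\circ I\circ\varphi_s\circ\eta.
\]
By theorem \ref{isolation}, the forward invariant set $X_s$ misses the closures of $V$ and of $F(E)$. So $Q$ is a conjugacy near $X$, and it agrees with $\Lambda$ on $X$.
\end{proof}

\section{The Proof of Theorem B}

We use the following theorem of Douady and Sullivan (see \cite[\S18]{M1}). If $c\in\mathcal L$, then $f_c$ has no Cremer point, and every cycle of Siegel discs has the critical point on its boundary. Moreover, each disc in the cycle is a Jordan domain, on whose boundary the return map is conjugate to an irrational rotation.

\begin{lem}\label{small}
Suppose $c\in\mathcal M\setminus L_{1/2}$ lies in a small copy of period $n\ge2$, and is not its root. Then the union of the small filled Julia sets $K^0,\dots,K^{n-1}$ is admissible.
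\end{lem}

\begin{proof}
The only copy of period $2$ lies in $L_{1/2}$, so $n\ge3$. Two distinct sets $K^i$ can meet only at a periodic point where at least two rays land (see \cite{Mc,M2}). If $z_1\in K^i$, then $z_1=f_c^2(z_1)$ also lies in $K^{i+2}\ne K^i$, with indices taken modulo $n$. This is impossible, since only one ray lands at $z_1$. The same argument applies to $z_2$.
\end{proof}

\begin{prop}\label{existence}
If $c\in\mathcal L\setminus L_{1/2}$, then $f_c$ and $f_{\mathbf B}$ are conformally mateable.
\end{prop}

\begin{proof}
We consider four cases.

\smallskip
\noindent\emph{Case i) There is an attracting or parabolic cycle in $\C$.} The critical orbit lies in the Fatou set and converges to this cycle. Its closure is admissible.

\smallskip
\noindent\emph{Case ii) There is a cycle of Siegel discs.} The union of their closures contains the critical point, and contains no repelling periodic point. It is admissible.

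\smallskip
\noindent\emph{Case iii) All cycles are repelling, and $c$ is renormalizable.} Lemma \ref{small} gives an admissible set.

\smallskip
\noindent\emph{Case iv) All cycles are repelling, and $c$ is not renormalizable.} This is theorem \ref{AY}.

\smallskip
In the first three cases, theorem A(iv) applies.
\end{proof}

\begin{prop}\label{uniqueness}
If $c\in\mathcal L\setminus L_{1/2}$ and $f_c$ has a Siegel disc, then only one map $R_a$ realizes the mating.
\end{prop}

\begin{proof}
Let $n$ be the period of the disc and $\lambda$ its multiplier. If $n=1$, then $a$ is determined by \eqref{multiplier}.

Suppose $n\ge2$. Let $R_a$ be the mating given by theorem A for the admissible set of lemma \ref{small}. By theorem A(i), $R_a^n$ has a quadratic-like restriction around the Siegel disc $\Delta_0$ which has the critical point on its boundary. Let $R_{a'}$ be another realization. The two maps are conjugate by a homeomorphism $\Phi$ which is conformal on $\cA_a$ and on the Siegel discs $\Delta_0,\dots,\Delta_{n-1}$.

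The map $\Phi$ carries the quadratic-like restriction to one for $R_{a'}^n$. Both restrictions straighten to $\lambda z+z^2$, so they are hybrid equivalent \cite{DH}. On $\overline{\Delta_0}$, the hybrid equivalence and $\Phi$ differ by a rotation which fixes the critical point, so they coincide. Thus $\Phi|_{\overline{\Delta_0}}$ extends quasiconformally to a neighbourhood. Pulling back by univalent iterates, the same holds for each $\overline{\Delta_i}$. These closed discs are pairwise disjoint, since small Julia sets meet only at periodic points.

Let $P$ be the union of the $\overline{\Delta_i}$ and of two small closed discs which form a forward invariant neighbourhood of $\{0,\infty\}$. Then $P$ is a finite union of disjoint closed Jordan discs, is forward invariant, and contains both critical values. Extend $\Phi|_P$ to a quasiconformal homeomorphism $\Phi_0$ of the sphere. After composing with finitely many smooth Dehn twists supported off $P$, we may assume that $\Phi_0$ is isotopic to $\Phi$ relative to $P$.

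The successive lifts $\Phi_p$ of $\Phi_0$ all have the same dilatation, and $\Phi_p$ agrees with $\Phi$ on $R_a^{-p}(P)$. The union of these sets is dense. Hence $\Phi$ is quasiconformal.

Multiply the Beltrami coefficient of $\Phi$ by $t\in[0,1]$ and integrate. This gives a path in the basilica family from $R_a$ to $R_{a'}$, along which the Siegel cycle keeps the multiplier $\lambda$. The parameters for which the $n$th iterate has a fixed point of multiplier $\lambda$ form an algebraic subset of $\C\setminus\{0\}$. This subset misses the hyperbolic parameter $1$, so it is finite. Therefore the path is constant, and $a=a'$.
\end{proof}

\begin{proof}[Proof of theorem B]
The equivalence follows from propositions \ref{obstruction} and \ref{existence}, and uniqueness is proposition \ref{uniqueness}. For the last assertion, apply theorem A with $X$ equal to the union of the closed Siegel discs. On this set, the semiconjugacy $\Lambda$ agrees with the quasiconformal homeomorphism $Q$.
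\end{proof}

\end{document}
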